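# MODEL COMPLETENESS OF THE PFAFFIAN CLOSURE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Adding the Rolle leaves to any o-minimal expansion of the real field gives a model complete structure, and the Pfaffian closure is model complete in the language of nested Rolle leaves. No analyticity is assumed. Over the real field, the tower defining the Pfaffian closure never stabilizes.

## INTRODUCTION

Let $\mathcal R$ be an o-minimal expansion of the real field, and let $\mathcal R_{\mathcal L}$ be its expansion by the Rolle leaves of all nonsingular definable 1-forms of class $C^1$ on the spaces $\mathbb R^n$. Put $\mathcal R_0:=\mathcal R$ and $\mathcal R_{k+1}:=(\mathcal R_k)_{\mathcal L}$. Speissegger [16] proved that the union $\mathcal P(\mathcal R)$ of this tower, the Pfaffian closure, is o-minimal. We strengthen his theorem as follows.

**Theorem.** *Let $\mathcal R$ be any o-minimal expansion of the real field.*

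1. *The structure $\mathcal R_{\mathcal L}$ is model complete. More precisely, each of its definable sets is a finite union of coordinate projections of sets*
$$\{z\in A:\ y_1=f_1(x_1),\dots,y_q=f_q(x_q)\}.$$
*Here $A$ is definable in $\mathcal R$, each $y_j$ is a coordinate and each $x_j$ a tuple of coordinates of $z$, and $f_j:\mathbb R^{n_j}\to\mathbb R$ satisfies $\nabla f_j=F_j(x,f_j)$ for a $C^1$ map $F_j$ definable in $\mathcal R$. If $\mathcal R$ admits $C^\infty$ (or analytic) cell decomposition, the $F_j$ and $f_j$ can be taken $C^\infty$ (or analytic).*
2. *Every set definable in $\mathcal P(\mathcal R)$ is a finite union of coordinate projections of nested Rolle leaves over $\mathcal R$. So $\mathcal P(\mathcal R)$ is generated by these leaves and is model complete in their language.*
3. *If $\mathcal R$ is the real field, then $\mathcal R_{k+1}$ defines more sets than $\mathcal R_k$ for every $k$. So "nested" cannot be omitted in (2).*

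Nested Rolle leaves are recalled in Section 5. For the Pfaffian sets of [16], that is, intersections of a definable set with finitely many Rolle leaves, part (1) gives a theorem of the complement.

**Corollary.** *The complement and the closure of a projection of a Pfaffian set are finite unions of projections of Pfaffian sets.*

Section 1 shows that integral manifolds of a definable foliation of codimension one lie, piecewise, in zero sets of functions as in (1). Section 2 translates implicit definability into linear algebra of differentials. The main step is in Section 3. It says, roughly, that a limit of a system spanned by integrable 1-forms is again spanned by integrable 1-forms, where one would expect only a triangular system. Part (1) follows in Section 4, and parts (2) and (3) in Section 5.

The closest earlier work is that of Lion and Speissegger [13]. They proved (2) when $\mathcal R$ admits analytic cell decomposition, and they state the general case as an open problem. The model completeness of $\mathcal R_{\mathcal L}$ is asked about in [16] and recorded as unknown in [17]. To our knowledge it is new even for the real field and for $\mathbb R_{\rm an}$, where $\mathcal R_{\mathcal L}$ is the structure of Lion and Rolin [11]. The frontier of a single analytic Pfaffian hypersurface was treated by Cano, Lion and Moussu [2]. Jones and Speissegger [8] showed that repeatedly adding total Pfaffian functions generates $\mathcal P(\mathcal R)$; by (1), such functions already generate each single step.

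Several of our tools are borrowed. Proposition 1.7 is a variant, with a direct proof, of the definable Haefliger theorem [12]. The use of differentials to detect implicit definability follows [4, 10], and the argument by shortest relations in Section 3 is modelled on Ax [1]. The reduction of complements to boundaries is due to Gabrielov [6] and Wilkie [18].

We do not settle van den Dries's conjecture that the real field with all Pfaffian chains with polynomial coefficients is model complete. For chains with definable coefficients (see [9, 13]), part (1) settles the case of length one only. Some closure assumption on the class of functions is necessary: van Hille, Jones, Kirby and Speissegger have announced a single chain that is not model complete [7].

**Conventions.** "Definable" means definable in $\mathcal R$ with real parameters, and our languages have a symbol for each definable set. We write $\mathcal S:=\mathcal P(\mathcal R)$. Numbered citations of [16] refer to its arXiv version. Manifolds are embedded.

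A **Rolle leaf** of a hyperplane field on a manifold $V$ is a maximal connected integral manifold, closed and embedded in $V$, such that every $C^1$ curve in $V$ joining two of its points is somewhere tangent to the field.

We use $C^p$ cell decomposition freely [3]. A $C^p$ cell is definably $C^p$ diffeomorphic to some $\mathbb R^d$. For an open cell, the diffeomorphism can be chosen to send vertical segments onto vertical lines. In particular each $C^p$ cell has a **positive form**: a definable $C^p$ function $\rho>0$ whose sets $\{\rho\le r\}$ are compact.

Besides the o-minimality of $\mathcal S$, we use two published facts.

* [16, Lemma 1.4] Let $\omega$ be a nonsingular $C^1$ form on an open set $U$, and let $L$ be an integral hypersurface closed in $U$. A connected manifold in $U$ that is tangent to $\ker\omega$ and meets $L$ is contained in $L$.
* [15] If $X\subseteq K^n$ is definable with parameters in an elementary extension $K$ of $\mathcal R$, then $X\cap\mathbb R^n$ is definable in $\mathcal R$.

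## 1. Total Functions and Integral Manifolds

**1.1. Definition.** Let $\mathcal F(\mathcal R)$ be the set of $C^1$ functions $f:\mathbb R^n\to\mathbb R$, $n\ge0$, such that $\nabla f(x)=F(x,f(x))$ for some definable $C^1$ map $F:\mathbb R^{n+1}\to\mathbb R^n$. Such an $f$ is $C^2$.

An **equation** on $\mathbb R^N$ is a condition $y=f(x)$, where $f\in\mathcal F(\mathcal R)$ and $(x,y)$ is a tuple of distinct coordinates. Its **form** is
$$\omega=dy-\sum_iF_i(x,y)\,dx_i.$$
Its solution set is a Rolle leaf of $\omega=0$ [16, Example 1.3].

A **basic set** is the set of solutions, in a definable set, of finitely many equations. An **existential set** is a finite union of coordinate projections of basic sets. Existential sets are definable in $\mathcal R_{\mathcal L}$. They are closed under finite unions, finite intersections, products and projections.

**1.2. Lemma.** *Let $V\subseteq\mathbb R^N$ be a connected $C^2$ manifold, and let $L$ be the solution set of an equation with form $\omega$.*

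1. *If $\omega$ vanishes on every tangent space of $V$, then $V\subseteq L$ or $V\cap L=\emptyset$.*
2. *If $\omega$ vanishes on no tangent space of $V$, then each component of $V\cap L$ is a $C^2$ manifold and a Rolle leaf of $TV\cap\ker\omega$ on $V$.*

*Proof.* Part (1) is [16, Lemma 1.4]. For (2), put $g:=y-f(x)$. Since $dg=\omega$ at the points of $L$, the set $V\cap L$ is a closed $C^2$ integral hypersurface of $V$. Its components are maximal by [16, Lemma 1.4]. Along a curve nowhere tangent to $\ker\omega$, the derivative of $g$ has the same sign at all zeros of $g$, so there is at most one zero. $\square$

The next lemma holds in every o-minimal expansion of the real field; we also use it in $\mathcal S$.

**1.3. Lemma.** *Let $U\subseteq\mathbb R^n$ be open and $g:U\times\mathbb R\to\mathbb R$ definable, with $g(x,\tau)\to0$ as $\tau\to+\infty$ for each $x$. Then on a dense open definable subset of $U$, the convergence is locally uniform and each $\partial_ig:=\partial g/\partial x_i$ tends to $0$.*

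*Proof.* Off a nowhere dense set, put $l_i(x):=\min(1,\lim_\tau|\partial_ig(x,\tau)|)$. By cell decomposition, each point of a dense open definable set has a closed box neighbourhood $Q$ and a $\tau_0$ such that, on $Q\times(\tau_0,\infty)$:

* $g$ is $C^1$ and each $l_i$ is continuous;
* each $\partial_ig$ has constant sign, and $|\partial_ig|\ge l_i/2$.

Since $g\to0$, the mean value theorem forces $l_i=0$ on $Q$. By monotonicity, the maximum of $|g(\cdot,\tau)|$ on $Q$ is attained at a vertex, so it tends to $0$. $\square$

**1.4. Definition.** Let $\alpha$ be a continuous nonsingular definable 1-form on an open set $U\subseteq\mathbb R^n$, and let $W\subseteq U$ be open. A **sweep** of $\alpha$ over $W$ is a definable $C^2$ map $P:W\times\mathbb R\to U$ with $P(w,0)=w$ and
$$P^*\alpha=b\,ds+\sum_ib_i\,dw_i,$$
where $b>0$ and each $b_i/b$ is bounded on $C\times\mathbb R$ for every compact $C\subseteq W$.

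**1.5. Lemma.** *There are finitely many definable open sets $W$, with union dense in $U$, over each of which $\alpha$ has a sweep.*

*Proof.* We use induction on $n$. Sweeps restrict to smaller open sets and are transported by definable $C^2$ diffeomorphisms. Discarding a nowhere dense set and permuting coordinates, we may assume that $U$ is an open $C^2$ cell on which the last coefficient of $\alpha$ has no zero. Straightening this cell, we assume that $U=\mathbb R^{n-1}\times\mathbb R$ and
$$\alpha=a\,dy+\beta,\qquad a>0,\qquad \beta=\sum_ia_i(x,y)\,dx_i.$$
If $n=1$, take $P(y,s):=y+s$. Now let $n>1$.

Put $\beta_+(x):=\lim_{y\to+\infty}\beta/|\beta|$ if $\beta(x,y)\ne0$ for all large $y$, and $\beta_+(x):=dx_1$ otherwise. Let $e_+:=\beta/|\beta|-\beta_+$ where $\beta\neq0$, and $e_+:=0$ elsewhere. Define $\beta_-$ and $e_-$ in the same way with $y\to-\infty$. Then
$$\beta=|\beta|(\beta_\pm+e_\pm).$$
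By Lemma 1.3 there is a dense open definable $V\subseteq\mathbb R^{n-1}$ on which the $\beta_\pm$ are continuous and $e_\pm\to0$ locally uniformly as $y\to\pm\infty$.

By the inductive hypothesis, it suffices to find a sweep over $W:=V'\times\mathbb R$, where $V'\subseteq V$ is an open $C^2$ cell over which the $\beta_\pm$ have sweeps $Q_\pm:V'\times\mathbb R\to V$. Write $Q_\pm^*\beta_\pm=c^\pm d\sigma+\sum_ic_i^\pm dx_i$.

Fix nondecreasing $C^2$ cubic splines $\varphi$ and $\psi$ such that

* $\varphi=0$ on $(-\infty,1]$ and $\varphi'=1$ on $[2,\infty)$;
* $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[1,\infty)$.

For $x\in V'$ and $s\ge0$, let $h(x,s)$ be the infimum of all $h\geq0$ such that, for both signs and all $y>h$,
$$|e_\pm(Q_\pm(x,\sigma),\pm y)|\cdot\|DQ_\pm(x,\sigma)\|\le c^\pm(x,\sigma)/2,\qquad\text{where }\sigma=\pm\varphi(s).$$
This function is definable and locally bounded. Let $\rho$ be a $C^2$ positive form on $W$. Choose an increasing definable $C^2$ function $g>0$ on $[0,\infty)$ such that
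$$g(r)>|y|+h(x,s)\quad\text{whenever }\rho(x,y)\le r\text{ and }0\le s\le r.$$
This is possible because the supremum of the right side is a finite, nondecreasing, definable function of $r$, and so is eventually $C^2$. For $w=(x,y)$ put
$$P(w,s):=\Big(Q_+(x,\varphi(s))+Q_-(x,-\varphi(-s))-x,\ \ y+s+\big(\psi(s)-\psi(-s)\big)\big(g(\rho(w))+g(s^2)\big)\Big).$$

Then $P(w,0)=w$, and the last component has $s$-derivative at least $1$. For $|s|\le1$ the first component is $x$, so $b\ge a>0$. For $s\ge1$ the first component is $Q_+(x,\varphi(s))$ and the last exceeds $h(x,s)$. Hence, with $c_n^+:=0$,
$$b\ge a+\tfrac12|\beta|\varphi'(s)c^+,\qquad |b_i|\le a\,|\partial_i(g\circ\rho)|+|\beta|\big(|c_i^+|+\tfrac12c^+\big).$$
So $b>0$, and for $s\ge2$,
$$|b_i|/b\le|\partial_i(g\circ\rho)|+2|c_i^+|/c^++1.$$
The right side is bounded when $w$ stays in a compact set. The case $s\le-1$ is symmetric, and for $|s|\le2$ boundedness follows from continuity. $\square$

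**1.6. Remark.** If $\mathcal R$ admits $C^r$ cell decomposition with $r\in\{\infty,\omega\}$, the sweeps can be taken $C^r$.

Indeed, by induction everything in the formula for $P$ can be taken $C^r$, except $\varphi$ and $\psi$. These are linear combinations of functions $\max(s-s_0,0)^3$. Replace $\max(u,0)$ by $(u+\sqrt{u^2+\epsilon^2})/2$ to obtain $P^\epsilon$. The map $P^\epsilon(w,s)-P^\epsilon(w,0)+w$ takes values in $U=\mathbb R^n$, is $C^2$ in $(w,s,\epsilon)$, is $C^r$ where $\epsilon\ne0$, and equals $P$ for $\epsilon=0$.

Substitute $\epsilon=\kappa(\rho(w)+s^2)$ with $\kappa>0$ definable and $C^r$. By continuity there is a positive decreasing definable $\delta$, tending to $0$, such that if $\kappa,|\kappa'|\le\delta$, then the new coefficients satisfy $\tilde b>b/2$ and $|\tilde b_i-b_i|<b$. The new map is then a sweep. Since $\delta$ is eventually $C^r$ and convex, $\kappa(u):=\delta(u+u_0)$ works for large $u_0$.

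**1.7. Proposition.** *Let $\alpha$ be a nonsingular definable $C^1$ form on an open set $U\subseteq\mathbb R^n$, with $\alpha\wedge d\alpha=0$. There are finitely many definable open sets $W$, with union dense in $U$, each with a definable $C^2$ diffeomorphism $\theta:W\to\mathbb R^n$ and a definable $C^1$ map $F:\mathbb R^{n+1}\to\mathbb R^n$, such that:*

1. *$\sum_iF_i(\theta(w),0)\,d\theta_i$ is a nowhere vanishing multiple of $\alpha$;*
2. *for every connected manifold $Y\subseteq W$ tangent to $\ker\alpha$, there is $f:\mathbb R^n\to\mathbb R$ with $\nabla f=F(x,f)$ and $f\circ\theta=0$ on $Y$.*

*Proof.* By Lemma 1.5 we may take $W$ to be an open $C^2$ cell with a sweep $P$. Identify $W$ with $\mathbb R^n$ by some $\theta$, and put $F_i:=-b_i/b$. Then (1) holds because $P(w,0)=w$.

The form $ds-\sum F_i\,dw_i=P^*\alpha/b$ is integrable, so $\nabla f=F(w,f)$ has a unique local solution through each point. Since $F$ is bounded on $C\times\mathbb R$ for compact $C$, local solutions continue along all paths. Since $\mathbb R^n$ is simply connected, they extend to $\mathbb R^n$. Finally, $Y\times\{0\}$ is tangent to $\ker P^*\alpha$. By Lemma 1.2(1), whose proof needs only a $C^1$ manifold, it lies in the graph of the solution through any of its points. $\square$

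In the situation of Remark 1.6, $F$ and $f$ can be taken $C^r$. Sections 2 to 4 then apply unchanged to the subclass of $\mathcal F(\mathcal R)$ given by $C^r$ maps $F$. This will prove the last sentence of part (1) of the theorem.

## 2. Differentials over an o-Minimal Structure

Let $K$ be an elementary extension of $\mathcal S$, and let $\mathcal T$ be $\mathcal S$ or one of the $\mathcal R_k$. Choose a basis of $K$ over $\mathbb R$ for $\mathcal T$-definable closure. Let $\Omega_{\mathcal T}(K)$ be the $K$-vector space freely generated by symbols $db$, for $b$ in this basis. If $c=g(b_1,\dots,b_n)$ with $g$ definable in $\mathcal T$, put $dc:=\sum\partial_ig(b)\,db_i$.

Definable functions are $C^2$ near independent tuples, so this is well defined. The chain rule holds for all $\mathcal T$-definable $C^1$ functions, and $d$ is universal with this property. The exterior derivative $d(\lambda\,dc)=d\lambda\wedge dc$ is also well defined. There are natural maps for extensions of $K$, and natural surjections for expansions of $\mathcal T$. We write $\Omega(K):=\Omega_{\mathcal R}(K)$.

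Let $C$ be a $\mathcal T$-definable $C^1$ manifold and $a\in C(K)$. Call $a$ **generic** in $C$ if it lies in no $\mathcal T$-definable set of smaller dimension. The chain rule gives:

**(D)** *If $\lambda\in K^n$ vanishes on $T_aC$, then $\sum\lambda_i\,da_i=0$ in $\Omega_{\mathcal T}(K)$. The converse holds if $a$ is generic in $C$.*

A $\mathcal T$-definable property of a generic point holds on a cell that contains the point and is open in $C$.

**2.1. Definition.** A **Pfaffian form** is an element
$$\omega=\lambda\Big(dy-\sum_iF_i(x,y)\,dx_i\Big)\in\Omega(K),$$
where $f$ and $F$ are as in Definition 1.1, $\lambda\in K$, $x\in K^n$ and $y=f(x)$. Let $N(K)$ be the span of the Pfaffian forms.

Pfaffian forms map to $0$ in $\Omega_{\mathcal S}(K)$. For $\lambda=1$ we have $dF_i=\sum_j\partial_j\partial_if\,dx_j+\partial_yF_i\,\omega$, so symmetry of the Hessian gives $d\omega=(\sum_i\partial_yF_i\,dx_i)\wedge\omega$. Hence every Pfaffian form satisfies
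$$d\omega\in\Omega(K)\wedge\omega.\tag{2.1}$$
These two properties characterize Pfaffian forms.

**2.2. Lemma.** *If $\eta\in\Omega(K)$ maps to $0$ in $\Omega_{\mathcal S}(K)$ and $\eta\wedge d\eta=0$, then $\eta$ is a Pfaffian form.*

*Proof.* Assume $\eta\ne0$. Write $\eta=\sum a_i(w)\,dw_i$ with $w\in K^n$ independent for $\mathcal R$ and the $a_i$ definable. On a definable open set containing $w$, the form $\alpha:=\sum a_i\,dw_i$ is $C^1$, nonsingular and integrable. So $w$ lies in one of the sets $W$ of Proposition 1.7.

Let $Y\subseteq W$ be an $\mathcal S$-definable $C^1$ cell in which $w$ is generic for $\mathcal S$. By (D), $\alpha$ vanishes on $T_wY$. Shrinking $Y$, we may assume that $Y$ is tangent to $\ker\alpha$. Proposition 1.7 gives an $f$ with $f(\theta(w))=0$, and the form of the equation $y=f(x)$ at $(\theta(w),0)$ is a nonzero multiple of $\eta$. $\square$

For a tuple $a$, we write $\langle da\rangle$ for the span of the $da_i$.

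**2.3. Lemma.** *Let $a\in K^m$ and $c\in K$.*

1. *If $dc\notin\langle da\rangle+N(K)$, and $X$ is existential with $(a,c)\in X(K)$, then $c$ is an interior point of the fiber $X(K)_a$.*
2. *If $dc\in\langle da\rangle+N(K)$, then $(a,c)\in Y(K)$ for some existential $Y\subseteq\mathbb R^{m+1}$ all of whose fibers over $\mathbb R^m$ are finite.*

*Proof.* Let $Z$ be a basic set, given by a definable set $A$ and equations with forms $\omega_1,\dots,\omega_q$, and let $z=(a,c,e)\in Z(K)$. Choose a definable $C^2$ cell $C\subseteq A$ in which $z$ is generic. Shrink it so that the successive intersections of $TC$ with the kernels of
$$\omega_1,\dots,\omega_q,\ da_1,\dots,da_m,\ dc$$
have constant dimension.

Apply Lemma 1.2 repeatedly. Each fiber of $C\cap Z$ over a point of $\mathbb R^m$ is a manifold, whose tangent spaces are the common kernels of the $\omega_j$ and $da_i$ in $TC$. By o-minimality it has finitely many components. By (D), the coordinate $c$ is locally constant on all these fibers if $dc$ lies in the span of the $\omega_j(z)$ and $da_i$ in $\Omega(K)$. Otherwise it is a submersion on all of them.

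So the projection of $C\cap Z$ to $\mathbb R^{m+1}$ has only finite fibers in the first case, and only open fibers in the second. This transfers to $K$. For (1), take $Z$ and $z$ witnessing $(a,c)\in X(K)$. For (2), take the equations and points of the Pfaffian forms that occur in the relation. $\square$

## 3. Residues of Pfaffian Forms

Fix an elementary extension $K$ of $\mathcal S$. Let $H$ be the field of germs at $+\infty$ of functions $K\to K$ definable in $K$ with parameters. It is an elementary extension of $K$, generated by the germ $t$ of the identity, and it carries the derivation $h\mapsto h'$.

Let $O\subseteq H$ be the valuation ring of germs with a limit in $K$. We write $\bar h$ for the limit, and $\mathfrak o$ for the ideal of germs with limit $0$. Let $B\subseteq H$ be the subfield of germs of $\mathcal S$-definable functions with *real* parameters, and let $T\subseteq\Omega(H)$ be the span of $\{db:b\in B\}$.

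Part (1) of the next lemma is a form of Thom's condition $(a_f)$; compare [14].

**3.1. Lemma.** *Let $\lambda,h\in O^n$.*

1. *If $\sum\lambda_i\,dh_i\in H\,dt$ in $\Omega_{\mathcal S}(H)$, then $\sum\bar\lambda_i\,d\bar h_i=0$ in $\Omega_{\mathcal S}(K)$.*
2. *If $\sum\lambda_i\,dh_i\in T$ in $\Omega(H)$, then $\sum\bar\lambda_i\,d\bar h_i=0$ in $\Omega(K)$.*

*Proof.* (1) Write $h_i=g_i(x,t)$, with $x\in K^m$ independent for $\mathcal S$ and the $g_i$ definable in $\mathcal S$. Near $x$, the function $g_i(\cdot,\tau)$ converges to a $C^1$ function $\bar g_i$. The hypothesis says that $\sum_i\lambda_i\partial_jg_i(x,t)=0$ for each $j$. By Lemma 1.3, applied to $g_i-\bar g_i$, the germ $\partial_jg_i(x,t)$ has limit $\partial_j\bar g_i(x)$. Now take limits.

(2) Choose $b=\beta(t)\in B^r$ with $\sum\lambda_i\,dh_i\in\langle db\rangle$, and a definable $C^1$ cell $M$ in which $(b,h)$ is generic. For $v\in\mathbb R^r$, let $\Gamma_v\subseteq\mathbb R^{2n}$ be the set of pairs $(p,\mu)$ such that $p\in M_v$ and $\mu$ vanishes on $T_pM_v$. By (D), $(h,\lambda)\in\Gamma_b(H)$. Put
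$$\Gamma:=\{z\in\mathbb R^{2n}:\ \operatorname{dist}(z,\Gamma_{\beta(\tau)})\to0\text{ as }\tau\to+\infty\}.$$
The set of real pairs $(z,\epsilon)$ with $\operatorname{dist}(z,\Gamma_b(H))<\epsilon$ is definable in $\mathcal R$ by [15]. Hence so is $\Gamma$. By transfer in $\mathcal S$, the set $\Gamma(K)$ consists of the limits of the points of $\Gamma_b(H)\cap O^{2n}$. The same holds for every other elementary extension of $\mathcal S$.

Choose a definable $C^1$ cell $C\subseteq\Gamma$ containing $(\bar h,\bar\lambda)$. By (D), it suffices to show that the form $\sum\mu_i\,dp_i$ vanishes on $TC$. If it does not, it is nonzero on an open subset of $C$. So it is nonzero at some point $z\in C(K^*)$ that is generic for $\mathcal S$, in some elementary extension $K^*$.

This $z$ is the limit of a point $(h^*,\lambda^*)\in\Gamma_b(H^*)$, where $H^*$ is the field of germs over $K^*$. By (D), $\sum\lambda_i^*\,dh_i^*\in\langle db\rangle\subseteq H^*dt$ in $\Omega_{\mathcal S}(H^*)$. By (1) and (D), the form vanishes on $T_zC$, a contradiction. $\square$

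Put $E:=\Omega(H)/T$, and let $E^\circ$ be the $O$-submodule generated by the classes of the $dh$ with $h\in O$. By Lemma 3.1(2) there is a well-defined $O$-linear **residue** map
$$\operatorname{res}:E^\circ\to\Omega(K),\qquad\sum\lambda_i\,dh_i\mapsto\sum\bar\lambda_i\,d\bar h_i.$$

Let $\iota:\Omega(H)\to H$ be the linear map with $\iota(dh)=h'$, extended to exterior powers by contraction. Let $D:=\iota d+d\iota$ be the Lie derivative, so that
$$D(\lambda\,dh)=\lambda'\,dh+\lambda\,d(h').$$
It preserves $T$, and so acts on $E$. A Pfaffian form has $\iota\omega=0$, so (2.1) gives
$$D\omega\in H\omega.\tag{3.1}$$

Call $\phi\in B$ **small** if $\phi h'\in\mathfrak o$ for all $h\in O$. Since $d\phi\in T$, we have $\phi D(\lambda\,dh)=\phi\lambda'\,dh+\lambda\,d(\phi h')$ in $E$. Therefore
$$\phi\text{ small and }\xi\in E^\circ\quad\Longrightarrow\quad\phi D\xi\in E^\circ\text{ and }\operatorname{res}(\phi D\xi)=0.\tag{3.2}$$

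**3.2. Lemma.** *For every nonzero $u\in\mathfrak o$ there is a small $\phi$ with $\phi u'/u\notin\mathfrak o$.*

*Proof.* We first find $s\in B\cap\mathfrak o$ with $|u|\le s$; uniform bounds of this kind are known, see [5]. Write $u=g(x,t)$ with $x$ independent for $\mathcal S$. By Lemma 1.3, $x$ lies in an $\mathcal S$-definable open cell $W$ on whose compact subsets $g(\cdot,\tau)\to0$ uniformly. Let $\rho$ be a positive form on $W$, and put
$$s(\tau):=1/\tau+\inf\{\epsilon>0:\ |g(w,\tau)|\le\epsilon\text{ whenever }\rho(w)\le1/\epsilon\}.$$
Then $s(\tau)\to0$. For each $w\in W$ we have $|g(w,\tau)|\le s(\tau)$ as soon as $s(\tau)<1/\rho(w)$. By transfer, $|u|\le s$.

Put $\phi:=s/s'=1/(\log s)'$; note that $\log$ is definable in $\mathcal S$. Suppose that $|\phi h'|\ge\epsilon$ for some positive $\epsilon\in K$. Then $|h'|\ge\epsilon|(\log s)'|$, and since $\log s\to-\infty$, the mean value theorem gives $h\notin O$. So $\phi$ is small.

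If $\phi u'/u\in\mathfrak o$, then $|(\log|u|)'|\le\frac12|(\log s)'|$. So $|u|\ge c\sqrt s$ for some positive $c\in K$, contradicting $|u|\le s$. $\square$

**3.3. Theorem.** *If $\eta\in E^\circ$ lies in the image of $N(H)$, then $\operatorname{res}\eta\in N(K)$.*

*Proof.* Suppose not. Choose a counterexample $\eta=\omega_1+\dots+\omega_q$, where the $\omega_j\in E$ are classes of Pfaffian forms and $q$ is least possible. Then the $\omega_j$ are linearly independent; let $V$ be their span. By minimality:

$(*)$ *if $\xi=\sum u_j\omega_j\in E^\circ$ and some $u_j$ is zero, then $\operatorname{res}\xi\in N(K)$.*

By (3.1) we can write $D\omega_j=\mu_j\omega_j$ with $\mu_j\in H$.

**Claim 1.** *If $\xi=\sum u_j\omega_j\in E^\circ$ and $\operatorname{res}\xi\in N(K)$, then all $u_j\in\mathfrak o$. In particular, $\phi\mu_j\in\mathfrak o$ for all small $\phi$.*

If $u_j\notin\mathfrak o$, then $\eta-\xi/u_j$ lies in $E^\circ$, has $j$-th coefficient zero, and has residue outside $N(K)$. This contradicts $(*)$. For the second statement, take $\xi=\phi D\eta$ and use (3.2).

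**Claim 2.** *If $\xi\in V\cap E^\circ$ and $\operatorname{res}\xi\in N(K)$, then $\operatorname{res}\xi=0$.*

Otherwise, take a counterexample $\xi=\sum u_i\omega_i$ with as few nonzero coefficients as possible, and fix $j$ with $u_j\ne0$. By Claim 1, $u_j\in\mathfrak o$. Let $\phi$ be given by Lemma 3.2 for $u_j$. By Claim 1 again,
$$\kappa:=\phi u_j'/u_j+\phi\mu_j\notin\mathfrak o.$$
Now $\phi D\xi=\sum\phi(u_i'+\mu_iu_i)\omega_i$ has $j$-th coefficient $\kappa u_j$, and its $i$-th coefficient is zero whenever $u_i=0$. So $\xi-\kappa^{-1}\phi D\xi$ has fewer nonzero coefficients than $\xi$. By (3.2) it lies in $E^\circ$ and has the same residue as $\xi$, a contradiction.

**Claim 3.** $\operatorname{res}(V\cap E^\circ)=K\operatorname{res}\eta$.

Let $\xi=\sum u_j\omega_j\in E^\circ$. If $u_1\notin O$, then $\eta-\xi/u_1$ has the same residue as $\eta$, contradicting $(*)$. So $u_1\in O$, and $\xi-u_1\eta$ has residue $0$ by $(*)$ and Claim 2.

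**Claim 4.** $\operatorname{res}\eta\wedge d(\operatorname{res}\eta)=0$.

Represent $\eta$ by $\sum\lambda_i\,dh_i\in\Omega(H)$ with $\lambda_i,h_i\in O$. This representative is a sum of Pfaffian forms representing the $\omega_j$ and of terms $\nu\,db$ with $b\in B$. Apply $d$ and use (2.1). It follows that $\sum d\lambda_i\wedge dh_i$ maps to $0$ in $\bigwedge^2(E/V)$.

Let $M\subseteq E^\circ$ be the $O$-module generated by the $d\lambda_i$ and $dh_i$. Both $M$ and $M/(M\cap V)$ are finitely generated and torsion-free over a valuation ring, hence free. So $M$ has a basis $e_1,\dots,e_s$ whose first $r$ members span $M\cap V$. The remaining members are $H$-linearly independent modulo $V$. Thus, in $\bigwedge^2_OM$,
$$\sum_id\lambda_i\wedge dh_i=\sum_{j\le r,\ j<l}c_{jl}\,e_j\wedge e_l\qquad\text{with }c_{jl}\in O.$$
Apply $\operatorname{res}$ to both sides. The left side becomes $d(\operatorname{res}\eta)$. By Claim 3, the right side becomes an element of $\operatorname{res}\eta\wedge\Omega(K)$. This proves Claim 4.

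Finally, $N(H)+T$ maps into $H\,dt$ in $\Omega_{\mathcal S}(H)$. By Lemma 3.1(1), $\operatorname{res}\eta$ maps to $0$ in $\Omega_{\mathcal S}(K)$. Claim 4 and Lemma 2.2 now give $\operatorname{res}\eta\in N(K)$, a contradiction. $\square$

**3.4. Corollary.** *Let $a\in K^m$ and $h\in O$. If $dh\in\langle da,dt\rangle+N(H)$, then $d\bar h\in\langle da\rangle+N(K)$.*

*Proof.* Since $N(K)$ maps into $N(H)$, we may discard coordinates of $a$ and assume that the $da_i$ are linearly independent modulo $N(K)$. Choose $\nu_i\in H$ with $dh-\sum\nu_i\,da_i\in N(H)+T$.

If some $\nu_i\notin O$, divide by one of largest absolute value. Theorem 3.3 then gives a nontrivial relation among the $da_i$ modulo $N(K)$, which is impossible. So all $\nu_i\in O$, and Theorem 3.3 gives $d\bar h-\sum\bar\nu_i\,da_i\in N(K)$. $\square$

## 4. Existential Sets

**4.1. Proposition.** *Let $X\subseteq\mathbb R^{m+1}$ be existential. There is an existential $Y\subseteq\mathbb R^{m+1}$ such that, for every $a\in\mathbb R^m$, the fiber $Y_a$ is finite and contains the boundary of $X_a$.*

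*Proof.* We may assume that $X$ is the projection of a basic set $Z$ whose definable part is a cell $A$. Let $K$ be an elementary extension of $\mathcal S$, let $a\in K^m$, and let $c$ be a boundary point of $X(K)_a$. By the compactness theorem, it suffices to find an existential $Y$ with finite fibers such that $(a,c)\in Y(K)$.

Let $\rho$ be a positive form on $A$. Let $X^*\subseteq\mathbb R\times\mathbb R^{m+1}$ be the projection of the basic set $\{(\tau,z):z\in Z,\ \rho(z)\le\tau\}$. The fibers $X^*_\tau$ are compact and increasing, with union $X$. So, with $H$ as in Section 3, the set $I:=X^*(H)_{(t,a)}$ is closed in $H$, and $I\cap K=X(K)_a$.

The set $I$ has finitely many boundary points. If none of them were in $c+\mathfrak o$, then for some positive $\epsilon\in K$ the interval $(c-\epsilon,c+\epsilon)$ would be contained in $I$ or disjoint from $I$. This contradicts the choice of $c$. So there is $h\in I$, not interior to $I$, with $\bar h=c$.

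By Lemma 2.3(1), $dh\in\langle da,dt\rangle+N(H)$. By Corollary 3.4, $dc\in\langle da\rangle+N(K)$. Lemma 2.3(2) now provides $Y$. $\square$

**4.2. Theorem.** *The complement of an existential set is existential.*

*Proof.* We use induction on the dimension of the ambient space, the case $\mathbb R^0$ being trivial. Let $X\subseteq\mathbb R^{m+1}$ be existential, and take $Y$ from Proposition 4.1. By o-minimality the numbers $|Y_a|$ are bounded. The sets $\{a:|Y_a|\ge i\}$ are existential, so by the inductive hypothesis the sets $A_i:=\{a:|Y_a|=i\}$ are too.

For $a\in A_i$, the set $Y_a$ cuts $\mathbb R$ into $i$ points and $i+1$ open intervals. Let $G_{ij}$ be the set of $(a,y)$ with $a\in A_i$ and $y$ in the $j$-th of these pieces. It is existential, since we can quantify existentially over $y_1<\dots<y_i$ in $Y_a$. Each piece is contained in $X_a$ or disjoint from it. So, with $\Pi$ the projection to $\mathbb R^m$,
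$$\mathbb R^{m+1}\setminus X=\bigcup_{i,j}G_{ij}\cap\Big(\big(\mathbb R^m\setminus\Pi(G_{ij}\cap X)\big)\times\mathbb R\Big).$$
This is existential by the inductive hypothesis. $\square$

The existential sets therefore form an o-minimal structure. In particular, their components are existential. It remains to see that Rolle leaves are existential. Here the Rolle property can be replaced by a condition that is clearly necessary.

**4.3. Proposition.** *Let $\omega$ be a nonsingular definable $C^1$ form on an open set $U$, and let $L$ be an integral hypersurface closed in $U$. If $L$ is definable in some o-minimal expansion of $\mathcal R$, then $L$ is existential.*

*Proof.* We show by induction on $\dim C$ that $L\cap C$ is existential for every definable $C\subseteq U$. We may decompose $C$ and discard pieces of smaller dimension. So assume that $C$ is a $C^2$ cell, identified with some $\mathbb R^d$, and that the restriction $\alpha$ of $\omega$ to $C$ is either zero or nonsingular.

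If $\alpha=0$, then $L\cap C$ is $C$ or empty, by [16, Lemma 1.4].

Otherwise $L\cap C$ is a closed integral hypersurface of $\alpha$. It is locally the graph of a solution of a system $\nabla g=G(x,g)$ with $G$ of class $C^1$. Symmetry of second derivatives shows that $\alpha\wedge d\alpha=0$ at its points. Decomposing again, we may assume that $\alpha$ is integrable, and that $C$ is a set $W$ as in Proposition 1.7.

The set $L\cap W$ has finitely many components. Each is a closed connected hypersurface of $W$ contained in some set $\{f\circ\theta=0\}$, which is a hypersurface by 1.7(1). So it is a component of that existential set. $\square$

Rolle leaves are definable in $\mathcal S$, so they are existential. Together with Theorem 4.2 and Remark 1.6, this proves part (1) of the theorem. The corollary follows, since Pfaffian sets are definable in $\mathcal R_{\mathcal L}$ [16, Lemma 4.2] and basic sets are Pfaffian.

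**4.4. Corollary.** *The kernel of $\Omega_{\mathcal R}(K)\to\Omega_{\mathcal R_1}(K)$ is $N(K)$.*

*Proof.* Clearly $N(K)$ lies in the kernel. If $c=g(a)$ with $g$ definable in $\mathcal R_1$, then the graph of $g$ is existential, so $dc\in\langle da\rangle+N(K)$ by Lemma 2.3(1). Hence the differentials of a basis of $K$ for $\mathcal R_1$ span $\Omega(K)/N(K)$. Their images in $\Omega_{\mathcal R_1}(K)$ are linearly independent. $\square$

## 5. The Pfaffian Closure

**5.1. Definition** ([13]). Let $M$ be a definable $C^2$ manifold, and let $TM=d_0\supset d_1\supset\dots\supset d_l$ be definable $C^1$ distributions, with $d_j$ of codimension $j$. Let $V_0=M$, and let $V_j$ be a Rolle leaf of $d_j$ on $V_{j-1}$ for $j=1,\dots,l$. We call $V_l$ a **nested Rolle leaf** over $\mathcal R$.

Nested Rolle leaves are definable in $\mathcal S$, for every $\mathcal R$ [13]. So part (2) of the theorem is the following statement.

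**5.2. Theorem.** *Every set definable in $\mathcal S$ is a finite union of projections of nested Rolle leaves over $\mathcal R$.*

*Proof.* Call $Z=A\cap L_1\cap\dots\cap L_q$ **triangular** if

* $A$ is definable in $\mathcal R$;
* each $L_j$ is the solution set of an equation $y=f_j(x)$ with $f_j\in\mathcal F(\mathcal S)$;
* the form of this equation agrees, at all points of $A\cap L_1\cap\dots\cap L_{j-1}$, with a 1-form $\omega_j$ with polynomial coefficients.

Let $\mathcal C$ be the class of finite unions of projections of triangular sets. It contains the definable sets. It is closed under finite unions, products, intersections with definable sets and projections, and hence under finite intersections.

Assume that $\mathcal C$ contains all sets definable in $\mathcal R_k$. Let $f\in\mathcal F(\mathcal R_k)$ satisfy $\nabla f=F(x,f)$. The graph of $F$ is a finite union of projections of triangular sets $Z$, with coordinates $(x,y,v,e)$, on which $v=F(x,y)$. Each set $Z\cap\{y=f(x)\}$ is triangular, with last form $dy-\sum v_i\,dx_i$. So the graph of $f$ is in $\mathcal C$. By part (1) of the theorem for $\mathcal R_k$, the class $\mathcal C$ contains all sets definable in $\mathcal R_{k+1}$. By induction, it contains all sets definable in $\mathcal S$.

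It remains to decompose a triangular set. By cell decomposition and induction on dimension, partition $A$ into definable $C^2$ cells $M$ on which each distribution
$$d_j:=TM\cap\ker\omega_1\cap\dots\cap\ker\omega_j$$
has constant dimension.

By Lemma 1.2 and induction on $j$, each component $V_j$ of $M\cap L_1\cap\dots\cap L_j$ is a $C^2$ integral manifold of $d_j$. Let $V_{j-1}$ be the component of the previous intersection that contains it. Then $V_j=V_{j-1}$ if $d_j=d_{j-1}$, and otherwise $V_j$ is a Rolle leaf of $d_j$ on $V_{j-1}$. Omitting repetitions, we see that each component of $M\cap Z$ is a nested Rolle leaf. There are finitely many, since $\mathcal S$ is o-minimal. $\square$

From now on $\mathcal R$ is the real field. For $m\ge1$, let $A(t)$ be the $m\times m$ matrix with entries $1/(t+j)$ in the positions $(j,j+1)$ and zeros elsewhere. Let $Y$ be the solution on $(0,\infty)$ of
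$$Y'=AY,\qquad Y(1)=I.$$
Part (3) of the theorem follows from the next result.

**5.3. Theorem.** *The matrix $Y$ is definable in $\mathcal R_k$ if and only if $m\le2^k$.*

The case $m=3$ shows that the dilogarithm is not definable in $\mathcal R_1$.

*Proof.* We prove sufficiency by induction on $k$, for every strictly upper triangular matrix $A$ that is semialgebraic and analytic. The case $k=0$ is trivial. If $m\le2^{k+1}$, split $Y$ into diagonal blocks $Y_1,Y_2$ of size at most $2^k$ and an upper right block $Y_{12}$. Then $Y_1$ and $Y_2$ are definable in $\mathcal R_k$, and
$$(Y_1^{-1}Y_{12})'=Y_1^{-1}A_{12}Y_2.$$
Antiderivatives of $C^1$ functions definable in $\mathcal R_k$ are definable in $\mathcal R_{k+1}$, so $Y$ is too.

For necessity, let $H$ be as in Section 3 with $K=\mathbb R$, and put $\Omega_k:=\Omega_{\mathcal R_k}(H)$. The operators $d$, $\iota$ and $D$ commute with the maps $\Omega_k\to\Omega_{k+1}$. Consider the real vector space
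$$V_k:=\{v\in\Omega_k:\ \iota v=0,\ Dv=0\}.$$

**Claim 1.** *The map $H\otimes_{\mathbb R}V_k\to\ker\iota$ is an isomorphism, and $dV_k\subseteq\bigwedge^2_{\mathbb R}V_k$.*

Injectivity follows by applying $D$ to a shortest relation, since the constants of $H$ are $\mathbb R$. Next, $\ker\iota$ is the union of the kernels $J_l$ of the maps $\Omega_k\to\Omega_l$, for $l\ge k$, because each $h\in H$ satisfies $dh=h'dt$ in some $\Omega_l$.

Suppose that $J_l$ is spanned by elements of $V_k$. Apply Corollary 4.4 and (3.1) to $\mathcal R_l$. They show that $J_{l+1}$ is spanned by $J_l$ and by elements $v$ with
$$Dv=\mu v+\sum a_iv_i,\qquad v_i\in V_k\cap J_l.$$
The field $H$ is closed under integration and exponentiation, and $e\,v-\sum(\int e\,a_i)v_i\in V_k$ for $e=\exp(-\int\mu)$. This proves surjectivity by induction on $l$.

Finally, for $v\in V_k$ we have $\iota\,dv=0$ and $D\,dv=0$. So $dv\in\bigwedge^2\ker\iota$, and its coefficients in a basis of $V_k$ are constant. This proves Claim 1.

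Let $\mathfrak m$ be the dual space of $V_k$, with the bracket given by $v([X,Z])=-dv(X,Z)$. Let $\mathfrak g$ be the Lie algebra of strictly upper triangular real $m\times m$ matrices, and put
$$\Theta:=Y^{-1}dY-Y^{-1}AY\,dt\in\mathfrak g\otimes\Omega_k.$$
Then $\iota\Theta=0$ and $d\Theta=-\Theta\wedge\Theta$, so $\Theta\in\mathfrak g\otimes V_k$. Thus $\Theta$ defines a linear map $\pi:\mathfrak m\to\mathfrak g$ that preserves brackets. Its image $\mathfrak g_k$ is a subalgebra. A functional $\gamma\in\mathfrak g^*$ vanishes on $\mathfrak g_k$ exactly when $\gamma(\Theta)=0$ in $\Omega_k$.

The superdiagonal entries of $\Theta$ are $d\log(t+j)-dt/(t+j)$. They are linearly independent in $\Omega_0$, since $t,\log(t+1),\dots,\log(t+m-1)$ are algebraically independent over $\mathbb R$. So $\mathfrak g_0+[\mathfrak g,\mathfrak g]=\mathfrak g$. Since $\mathfrak g$ is nilpotent, $\mathfrak g_0=\mathfrak g$.

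**Claim 2.** $\mathfrak g_{k+1}\supseteq[\mathfrak g_k,\mathfrak g_k]$.

Let $\gamma$ vanish on $\mathfrak g_{k+1}$, and put $v:=\gamma(\Theta)\in V_k$. We must show that $v$ vanishes on all brackets of $\mathfrak m$. Since $\mathfrak g$ is nilpotent,
$$v\circ\operatorname{ad}_X^m=0\qquad\text{for all }X\in\mathfrak m.\tag{5.1}$$

By Corollary 4.4, $v=\eta_1+\dots+\eta_q$ for linearly independent Pfaffian forms $\eta_i$ over $\mathcal R_k$. Since $Dv=0$, (3.1) shows that each $\eta_i\in V_k$. By (2.1) and Claim 1, $d\eta_i=\theta_i\wedge\eta_i$ with $\theta_i\in V_k$.

Put $\mathfrak h:=\bigcap\ker\eta_i$. For $X\in\mathfrak h$ we have $\eta_i\circ\operatorname{ad}_X=-\theta_i(X)\eta_i$. So (5.1) gives $\sum\theta_i(X)^m\eta_i=0$, and all $\theta_i(X)$ vanish. Hence the bracket descends to $\mathfrak m/\mathfrak h$, as does $v$.

Let $e_1,\dots,e_q$ be the basis of $\mathfrak m/\mathfrak h$ dual to the $\eta_i$. For $l\ne i,j$, the form $\eta_l$ vanishes on $Z:=[e_i,e_j]$. So $Z=ae_i+be_j$, and therefore
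$$[e_i,Z]=bZ,\qquad[e_j,Z]=-aZ.$$
By (5.1), $a^mv(Z)=b^mv(Z)=0$. Hence $v(Z)=0$, which proves Claim 2.

It follows that $\mathfrak g_k$ contains the $k$-th derived algebra of $\mathfrak g$. This consists of the matrices supported in the positions $(i,j)$ with $j-i\ge2^k$, so it is nonzero if $m>2^k$. But if $Y$ is definable in $\mathcal R_k$, then $dY=Y'dt$ in $\Omega_k$, so $\Theta=0$ and $\mathfrak g_k=0$. $\square$
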